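\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\setlist[enumerate,1]{label=(\arabic*),leftmargin=2.6em}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Cs}{\mathrm{C}^*}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\inte}{int}

\title[Cartan Subalgebras with Manifold Spectra]{Cartan Subalgebras with Manifold Spectra in Classifiable $\Cs$-Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

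\begin{document}

\begin{abstract}
Let $M$ be a closed connected parallelizable manifold of dimension at least four. We show that every unital classifiable $\Cs$-algebra is the $\Cs$-algebra of a twisted \'etale Lie groupoid with unit space $M$, and has a Cartan subalgebra with spectrum $M$. In the stably finite case we obtain continuum many pairwise nonconjugate $\Cs$-diagonals with spectrum $M$, and dimension three suffices when $K_0$ is torsion-free. Thus the CAR algebra has a $\Cs$-diagonal with spectrum $S^3$. The Jiang--Su algebra has one with spectrum $S^n$ for every $n\geq3$. Neither algebra has a $\Cs$-diagonal whose spectrum is the circle.
\end{abstract}

\maketitle

\section{Introduction}

A Cartan subalgebra presents a $\Cs$-algebra as a dynamical system. By the theorems of Kumjian \cite{K} and Renault \cite{R}, separable Cartan pairs correspond to twisted, topologically principal \'etale groupoids, and $\Cs$-diagonals correspond to principal ones. The spectrum of the subalgebra is the space on which the dynamics takes place. One therefore wants to know which spaces occur for a given algebra, and how many Cartan subalgebras share a given spectrum. We count them up to conjugacy by automorphisms of the ambient algebra.

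For classifiable $\Cs$-algebras the existence problem is settled. Li proved that they all have Cartan subalgebras, and that the stably finite ones have $\Cs$-diagonals \cite{L}. Evington and Sibbel obtained $\Cs$-diagonals in all UCT Kirchberg algebras \cite{ES}, and Ivanov and Raad removed the twist from the stably finite models \cite{IR}.

Much less is known about the possible spectra, a problem raised in \cite[Section~1]{L2}. The CAR algebra has nonstandard diagonals whose spectrum is the Cantor set \cite{KW} or its product with a circle \cite{B}. Kumjian found an AF algebra with a Cartan subalgebra whose spectrum is a circle \cite{K2}. The Jiang--Su algebra $\mathcal Z$ has diagonals over the point-like spaces of Deeley, Putnam and Strung \cite{DPS}, and over a continuum which is not locally connected \cite{OW}. The most general result we know which determines a connected spectrum is due to Li \cite{L2}. It gives continuum many diagonals with Menger curve spectrum in every unital stably finite classifiable algebra with torsion-free $K_0$ and trivial $K_1$. Cui \cite{Cu} recently treated an algebra outside this class, with $K_0\cong\Z[1/3]$ and $K_1\cong\Z/2\Z$. He found infinitely many nonconjugate diagonals whose spectrum is the dense amalgam of circles.

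None of the spectra just listed for $\mathcal Z$ or the CAR algebra is a manifold. To our knowledge it was not known whether a manifold can occur in either algebra. Manifolds are the natural test case. Indeed, the groupoid of a simple algebra is minimal, so a polyhedron can be a spectrum only if it is a topological manifold without boundary. We show that a single manifold, for instance $\T^4$ or $S^7$, serves for all unital classifiable algebras at once, and that the dynamics can be smooth.

\begin{maintheorem}[See Theorems~\ref{finite} and~\ref{infinite}]\label{A}
Let $M$ be a closed connected parallelizable manifold of dimension at least four, and let $A$ be a unital classifiable $\Cs$-algebra. Then $A\cong \Cs_r(G,\Sigma)$ for a smooth twist $\Sigma$ over a topologically principal Hausdorff \'etale Lie groupoid $G$ with unit space $M$. In particular, $A$ has a Cartan subalgebra with spectrum $M$.
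\end{maintheorem}

In the stably finite case the groupoid can be principal, more manifolds are allowed, and the spectrum is far from determining the inclusion.

\begin{maintheorem}[See Theorems~\ref{finite} and~\ref{many}]\label{B}
Let $A$ be a unital stably finite classifiable $\Cs$-algebra and let $M$ be a closed connected smooth manifold of dimension $n\geq3$. If $n=3$, assume that $K_0(A)$ is torsion-free. Assume also one of the following:
\begin{enumerate}
\item $M$ is parallelizable;
\item $M$ minus a point is parallelizable, and $[1_A]$ generates a direct summand of $K_0(A)$.
\end{enumerate}
Then $A$ contains continuum many pairwise nonconjugate $\Cs$-diagonals with spectrum $M$. Each comes from a smooth twist over a principal \'etale Lie groupoid.
\end{maintheorem}

Orientable $3$-manifolds are parallelizable. Hence every closed connected orientable $3$-manifold is the spectrum of continuum many diagonals in $\mathcal Z$, in each UHF algebra, and in the algebra of \cite{Cu}. Case (2) applies to $\mathcal Z$ and all spheres $S^n$ with $n\geq3$. Some restriction on the dimension is necessary.

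\begin{maintheorem}[See Theorem~\ref{circle}]
Neither $\mathcal Z$ nor a UHF algebra has a $\Cs$-diagonal whose spectrum is the circle.
\end{maintheorem}

We do not settle the case of surfaces. We also do not claim that our Cartan subalgebras of Kirchberg algebras are diagonals.

In the inductive limit constructions of \cite{L,L2,Cu} the spectrum is an inverse limit. Here it stays fixed, and we enlarge an equivalence relation on $M$ by surgery on its orbit space, which is a non-Hausdorff manifold. The twist serves to kill the Bott class. The main difficulty is to impose relations in $K_0$ while preserving all traces. We represent a class of trace zero by pairs of immersed balls which avoid the mass (Lemma~\ref{caps}). We then kill it by exchanging the two balls of each pair (Proposition~\ref{moves}(2)).

Several ingredients are borrowed. The $\Cs$-algebras of non-Hausdorff manifolds and their functoriality are studied in \cite{HKS,CHR,DGY,DEGY}. Our Gysin classes are a twisted form of those of Connes and Skandalis \cite{CS}, and Lemma~\ref{tube} is Haefliger's construction \cite{Ha}. Breaking a regular homotopy into folds goes back to Po\'enaru \cite{Po}. To distinguish diagonals we use connected components of the groupoid, following Li \cite{L2}, and a set of multiplicities in the spirit of Cui \cite{Cu}.

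Section~\ref{prelim} contains the preliminaries and Section~\ref{surgery} the geometric constructions. Sections~\ref{sfin} and~\ref{skir} treat stably finite algebras and Kirchberg algebras. Section~\ref{scirc} treats the circle.

\section{Preliminaries}\label{prelim}

\subsection{Cartan subalgebras and classification}
Let $(G,\Sigma)$ be a twisted second countable Hausdorff \'etale groupoid. If $G$ is topologically principal, then $C_0(G^{(0)})$ is a Cartan subalgebra of $\Cs_r(G,\Sigma)$. It is a $\Cs$-diagonal exactly when $G$ is principal. Every separable Cartan pair arises in this way, and it determines $G$ \cite{K,R}.

\emph{Classifiable} means separable, simple, nuclear, $\mathcal Z$-stable and satisfying the UCT. A unital classifiable algebra $A$ is either a Kirchberg algebra or stably finite. It is determined by $K_*(A)$, $[1_A]$, the trace simplex $T$ and the pairing $\rho\colon K_0(A)\to\Aff(T)$; see \cite{Ph,GLN,EGLN,TWW,CGSTW}.

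Write $a\gg0$ if $a\in\Aff(T)$ is strictly positive. With the strict order, $\Aff(T)$ is a dimension group, so it satisfies Shen's condition.

\begin{lemma}[\cite{EHS,Go}]\label{shen}
Given $w_1,\dots,w_k\gg0$, there are $v_1,\dots,v_l\gg0$ and integers $a_{ji}\geq0$ such that $w_j=\sum_ia_{ji}v_i$, and such that every integer relation $\sum_jm_jw_j=0$ implies $\sum_jm_ja_{ji}=0$ for all $i$.
\end{lemma}

\subsection{Twisted spaces}
Manifolds are smooth, second countable and Hausdorff. Fix $n\geq3$.

\begin{definition}
A \emph{twisted space} is an oriented $n$-manifold $Y$ for which the Hausdorff axiom is dropped, together with a bundle gerbe. The gerbe is given by a surjective local diffeomorphism $X\to Y$ from a manifold and a smooth twist over $X\times_YX$. A \emph{morphism} $Y\to Y'$ is an orientation preserving local diffeomorphism together with a stable isomorphism between the gerbe of $Y$ and the pullback of the gerbe of $Y'$.
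\end{definition}

A gerbe on a manifold has a class in $H^3(\,\cdot\,;\Z)$, which vanishes exactly when the gerbe is trivial. Two trivializations differ by a line bundle \cite{MS}. Oriented $n$-manifolds are given the trivial gerbe. A morphism on a closed ball is understood to be defined on a neighbourhood of it. When morphisms are said to agree on a set, their gerbe data are identified there too.

A morphism $p\colon X\to Y$ from a manifold defines the principal \'etale Lie groupoid $R(p)=X\times_YX$. Comparing the trivializations at the two ends of an arrow gives a smooth twist over $R(p)$. Its $\Cs$-algebra $\Cs(p)$ is a Fell algebra with spectrum $p(X)$, and the irreducible representation at $y$ acts on $\ell^2(p^{-1}(y))$ by compact operators \cite{HKS,CHR}.

If $p$ and $q$ are surjective, then $\Cs(p)$ and $\Cs(q)$ are full corners of $\Cs(p\sqcup q)$. We may thus put $K_*(Y)=K_*(\Cs(p))$. Open subsets give ideals, so closed subsets give six-term sequences, and $K_*$ commutes with increasing unions. For a morphism $j\colon Y\to Y'$, the groupoid $R(p)$ is open in $R(jp)$. Hence $\Cs(p)\subseteq\Cs(jp)$, which defines $j_*\colon K_*(Y)\to K_*(Y')$.

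The representation at $y$ gives a \emph{rank} $\rk_y\colon K_0(Y)\to\Z$. For $y'\in Y'$ with finite preimage,
\begin{equation}\label{rank}
\rk_{y'}\circ j_*=\sum_{j(y)=y'}\rk_y .
\end{equation}
For connected $Y$, any chart sends the generator of $K^*(\R^n)$ to the same \emph{Bott class} $\beta\in K_n(Y)$.

A point is \emph{regular} if some compact ball around it is closed in $Y$. Regular points form an open set, on which $\rk_y$ is locally constant. A regular point can be separated from any compact set not containing it. A \emph{regular ball} is an embedded closed ball consisting of regular points; it is closed in $Y$.

\begin{definition}
Let $N$ be a simply connected oriented $n$-manifold and $C\subset N$ a closed set with $N\setminus C$ connected and nonempty. Let $g$ be a morphism to $Y$ defined near the closure of $N\setminus C$. The space $Y'=Y\cup_gC$ is obtained from $Y\sqcup N$ by identifying each $x\in N\setminus C$ with $g(x)$. We say that $C$ is \emph{attached} to $Y$. If $g$ is an open embedding of all of $N$, we say that $C$ is \emph{doubled}.
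\end{definition}

The map $N\to Y'$ is locally injective, so $Y'$ is locally Euclidean. The gerbe extends, since only unit arrows are added over $C$. Thus $Y'$ is a twisted space containing $Y$ as an open subset with complement $C$. After a doubling there is a retraction morphism $Y'\to Y$.

\begin{lemma}\label{attach}
\begin{enumerate}
\item There is a six-term sequence $K_*(Y)\to K_*(Y')\to K^*(C)\to K_{*+1}(Y)$. The last map is the boundary map into $K^{*+1}(N\setminus C)$ followed by $g_*$.
\item If $Y$ is simply connected, so is $Y'$.
\item Interior points of $C$ are regular. A regular point of $Y$ outside the closure of $g(\partial C)$ is regular in $Y'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is naturality for $N\to Y'$. For (2), take a loop based in $Y$. It lifts to $N$ over the preimage of $C$, hence over a neighbourhood of that preimage. So it is a product of paths in $Y$ and images of paths in $N$ with ends in $N\setminus C$. The latter can be deformed into $N\setminus C$. For (3), a ball in $\inte C$ is closed in $Y'$. So is a regular ball of $Y$ missing $g(\partial C)$, because its preimage in $N$ is closed.
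\end{proof}

Below, $g(\partial C)$ is always a closed hypersurface of $\R^n$ or lies in a smooth image of a compact manifold of dimension less than $n$. Each attachment therefore preserves density of the regular points.

\subsection{Gysin classes}
Let $\Fr(Y)$ be the oriented frame bundle. Continuous maps from manifolds into $\Fr(Y)$ can be smoothed chart by chart, as usual.

\begin{lemma}\label{tube}
Let $Z$ be a compact manifold, possibly with boundary, and let $\gamma\colon Z\to\Fr(Y)$ be smooth. There is a smooth map $e\colon Z\times\R^n\to Y$ such that $e(z,\cdot)$ is a local diffeomorphism with derivative $\gamma(z)$ at $0$. Its germ along $Z\times\{0\}$ may be prescribed near a closed subset of $Z$.
\end{lemma}

\begin{proof}
Let $g\colon Z\to Y$ underlie $\gamma$. Consider germs along the graph of $g$ of maps $Z\times Y\to\R^n$ which vanish on the graph and have derivative $\gamma(z)^{-1}$ in the $Y$-direction. They exist locally, and they are closed under affine combinations with coefficients in $C^\infty(Z)$. A partition of unity on $Z$ gives a global germ. Its fibrewise inverse is a germ along $Z\times\{0\}$. Since $Z\times\R^n$ is paracompact, this germ is represented on $Z$ times a small ball. Reparametrize the ball.
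\end{proof}

Suppose that a trivialization of the gerbe along $\gamma$ is given. Then $(z,v)\mapsto(z,e(z,v))$ is a morphism $Z\times\R^n\to Z\times Y$ in dimension $\dim Z+n$. It sends the Thom class to an element of $K_n(C(Z)\otimes \Cs(p))$. If $Z$ is closed and spin, pairing with the Dirac class of $Z$ gives
\[
\gamma_!\in K_{n+\dim Z}(Y).
\]
It is natural for morphisms and has the following properties.
\begin{enumerate}[label=(G\arabic*)]
\item It is invariant under spin bordisms carrying a trivialization, and so additive under connected sums. Indeed, the class above extends over the bordism, where the Dirac class of the boundary vanishes.
\item Let $F\cong\R^d$ be a closed submanifold of $Y$ which $\gamma$ meets transversally in finitely many points. Then $\gamma_!$ restricts to the Bott class of $F$ times the intersection number, because Thom classes restrict to Thom classes. In particular, for $Z=S^n$ the rank $\rk_y(\gamma_!)$ is the local degree at $y$. This fixes our signs.
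\item Changing the trivialization by a line bundle amounts to twisting the Dirac operator by it. The Hopf bundle on $S^2$ has index $\pm1$. Hence for $Z=S^2$ such a change alters $\gamma_!$ by a multiple of $\beta$. Also, $\gamma\circ\mathrm{pr}_2\colon S^2\times Z\to\Fr(Y)$, with the trivialization changed by the Hopf bundle, has class $\pm\gamma_!$.
\end{enumerate}

Call $x\in K_0(Y)$ \emph{spherical} if $x=\gamma_!$ for a map $\gamma\colon S^n\to\Fr(Y)$ along which the gerbe is trivial. For connected $Y$ these classes form a subgroup.

We use the Gromov--Phillips theorem, applied to the foliation by the fibres of a submersion.

\begin{theorem}[\cite{Gr,Phi}]\label{GP}
Let $e\colon X\to Y$ be a submersion from a manifold, and let $W$ be an $n$-manifold without compact components. Consider the space of smooth maps $h\colon W\to X$ for which $eh$ is a local diffeomorphism. The differential is a weak homotopy equivalence from this space to the space of fibrewise isomorphisms $TW\to e^*TY$.
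\end{theorem}

\section{Surgery on twisted spaces}\label{surgery}

\subsection{Handles and the initial space}

\begin{lemma}\label{handle}
Let $2\leq k\leq n-1$, and let $\gamma\colon S^k\to\Fr(Y)$ carry a trivialization of the gerbe. One can attach $C\cong D^{k+1}\times\R^{n-k-1}$ to $Y$ so that the boundary map sends a generator of $K^*(C)\cong\Z$ to $\gamma_!$. The attaching map can avoid finitely many given disjoint regular balls.
\end{lemma}

\begin{proof}
As $k<n$, we can push $\gamma$ off the balls and work in their complement. Lemma~\ref{tube} and Theorem~\ref{GP} give a morphism $g$ near $S^k\subset\R^{k+1}\subset\R^n$ whose derivative along $S^k$ is homotopic to $\gamma$. Use it to attach a thin handle, with $N\cong\R^n$ and $N\setminus C\cong S^k\times\R^{n-k}$.

Let $\iota$ be the core sphere of $N\setminus C$ with the constant frame. By (G2), $\iota_!$ restricts to a generator on a fibre $\R^{n-k}$. The complement of the fibre is a chart, so $\beta$ and $\iota_!$ form a basis of $K^*(N\setminus C)$. In $K^*(N)$ we have $\iota_!=0$, while $\beta$ is a generator. So the boundary map has image $\Z\iota_!$, and $g_*\iota_!=\gamma_!$.
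\end{proof}

The basic example is the following space $E$. Attach $C=D^3\times\R^{n-3}\subset N=\R^n$ to $\R^n$ by the inclusion of $(\R^3\setminus\{0\})\times\R^{n-3}$, using the Hopf bundle as the isomorphism of gerbes. By the proof above and (G3), the boundary map hits $\beta$. Hence
\[
K_*(E)=0 .
\]
The two copies of $D^3\times\{0\}$, with the constant frame, form a map $\eta\colon S^3\to\Fr(E)$. The class of the gerbe along $\eta$ generates $H^3(S^3;\Z)$.

For a closed manifold $M$ and a morphism $\pi\colon M\to Y$, write $[\pi]=\pi_*[1]\in K_0(Y)$.

\begin{proposition}\label{initial}
Let $\Lambda_0,\Lambda_1$ be countable abelian groups, with $\Lambda_0=0$ if $n=3$. Let $M$ be a closed connected $n$-manifold which is parallelizable off a point. There are a simply connected twisted space $Y\supset E$ with dense regular points and a morphism $\pi\colon M\to Y$ such that
\[
K_0(Y)=\Lambda_0\oplus\Z[\pi],\qquad K_1(Y)=\Lambda_1 .
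\]
The elements of $\Lambda_0$ are spherical and have rank zero everywhere. The class $[\pi]$ has rank one at some regular point and rank zero at another. It is spherical if $M$ is parallelizable. The space $Y$ is obtained from $\R^n$ by countably many attachments of sets which are the closures of their interiors.
\end{proposition}

\begin{proof}
Start with $E$, so that $\beta=0$ from now on. Choose presentations of $\Lambda_0$ and $\Lambda_1$ with linearly independent relations.

For each generator of $\Lambda_1$, double a copy of $D^{n-1}\times\R$ inside a regular ball. For each generator of $\Lambda_0$, double a copy of $D^{n-2}\times\R^2$. Each doubling adds a free generator to $K_1$, respectively $K_0$. By (G2) it is the Gysin class of the sphere formed by the two cores. By (G1), each relation is then the class of a sphere of dimension $n-1$ or $n-2$ with trivial gerbe. Kill it by Lemma~\ref{handle}. The relations are independent, so this creates no further classes.

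We perform these steps in a sequence. After each step we select a regular ball in the next member of a countable base, and we make all later attaching maps avoid it. The union $Y_*$ is simply connected, has dense regular points, and satisfies $K_i(Y_*)=\Lambda_i$. The elements of $\Lambda_0$ have the form $\alpha_!$ with $\alpha\colon S^{n-2}\to\Fr(Y_*)$, so their ranks vanish by (G2).

We show that $\alpha_!$ is spherical; here $n\geq4$. Deform $\eta$ to be constant on a disc $D^3$, with value $\alpha(\mathrm{pt})$. Let $Z$ be $S^3\times S^{n-2}$ minus a small open ball. It deformation retracts onto
\[
(S^3\times\mathrm{pt})\cup(D^3\times S^{n-2}).
\]
So $\eta$ and $\alpha\circ\mathrm{pr}_2$ extend to a map $Z\to\Fr(Y_*)$. The class of the gerbe on $Z$ is the pullback of a generator of $H^3(S^3;\Z)$. Hence the gerbe is trivial on $Z'=Z\setminus(\inte D^3\times S^{n-2})$. On $S^2\times S^{n-2}$, a trivialization over $Z'$ differs from that of $\alpha$ by a line bundle of degree $\pm1$ on the first factor. After correcting by a line bundle from $S^{n-2}$, we may assume it is pulled back from the first factor. Now $Z'$ is a spin bordism from $S^2\times S^{n-2}$ to $S^n$. By (G1) and (G3), $\alpha_!$ is spherical.

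By \cite{Hi} there is an immersion $g\colon M\setminus\{\mathrm{pt}\}\to\R^n$ whose derivative is homotopic to a given parallelization. If $M$ is parallelizable, use a parallelization defined on all of $M$. Identify $\R^n$ with the interior of a small regular ball of $Y_*$. Attach along $g$ a closed ball $C\subset M$ around the point. This gives $Y$ and $\pi$.

The class $[\pi]$ restricts to the generator of $K^0(C)$, which gives the stated $K$-groups. Its rank is one at the centre of $C$ and zero outside $\pi(M)$.

Suppose that $M$ is parallelizable. The parallelization over a slightly larger ball maps its boundary null-homotopically into $\Fr(\R^n)$. We obtain a sphere in $\Fr(\R^n\cup_gC)$ of degree one at the centre of $C$. Its class differs from $[\pi]$ by an element of $K^0(\R^n)$, which vanishes in $Y$.
\end{proof}

\subsection{Fingers}

\begin{lemma}\label{fingers}
Let $Y$ be connected, and let $g\colon X\to Y$ be a morphism from a manifold with boundary. Let $O\subseteq X$ be an open set meeting $\partial X$, and let $S$ be a finite set of regular points missed by $g(O)$. Let $g_1,\dots,g_r\colon D^n\to Y$ be morphisms. Then $g$ can be changed on a compact subset of $O$ so that it restricts to $g_1,\dots,g_r$ on disjoint parametrized balls $D_i\subset O\setminus\partial X$, and $O\cap g^{-1}(S)\subseteq\bigcup_iD_i$.
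\end{lemma}

\begin{proof}
Enlarge the domain of each $g_i$ slightly, without adding preimages of $S$. Choose distinct points of $O\cap\partial X$ and one boundary point of each enlarged ball. Join their images by immersed arcs in $Y\setminus S$ which leave and arrive transversally. Thicken the arcs by Lemma~\ref{tube}. Orientations agree at both ends and the gerbe is trivial along arcs. So we obtain a morphism on the boundary connected sum of $X$ with $r$ balls. This sum is diffeomorphic to $X$ by a map which is the identity outside a compact subset of $O$.
\end{proof}

\begin{lemma}[Finger move]\label{move}
Let $Y$ be simply connected, let $c$ be a regular ball with centre $y$, and let $S$ be a finite set of regular points outside $c$. Let $g_1,\dots,g_r\colon D^n\to Y\setminus c$ be morphisms. There are a simply connected twisted space $Y'\supset Y\setminus c$ and a morphism $j\colon Y\to Y'$ such that:
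\begin{enumerate}
\item $j_*$ is an isomorphism, and $j$ is the identity on $Y\setminus c$;
\item $j$ restricts to $g_i$ on disjoint balls $D_i\subset c$, and $c\cap j^{-1}(S)\subseteq\bigcup_iD_i$;
\item $j(y)$ and the points of $S$ are regular in $Y'$, and $j^{-1}(j(y))=\{y\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $B(t)$ for the closed ball of radius $t$, and identify $c$ with $B(4)$. The space $Y^\circ=Y\setminus B(1)$ is simply connected by van Kampen's theorem. Apply Lemma~\ref{fingers} to the inclusion $B(4)\setminus\inte B(2)\to Y^\circ$, changing it only inside $B(3)$, and call the result $g$. Put $Y'=Y^\circ\cup_gB(2)$. Let $j$ be the canonical map on $\inte c$ and the identity elsewhere. Then (2) and (3) hold.

The map $j$ sends $Y\setminus B(2)$ into $Y^\circ$ and is a homeomorphism between the complements. The inclusions of $Y\setminus B(3)$ into $Y\setminus B(2)$ and into $Y^\circ$ are isomorphisms on $K$-theory, since $K^*(S^{n-1}\times(0,1])=0$. As $j$ is the identity on $Y\setminus B(3)$, the five lemma gives (1).
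\end{proof}

\subsection{Ball pairs}
A \emph{ball pair} consists of two morphisms $b,b'\colon D^n\to Y$ which agree near $\partial D^n$. Their derivatives form a map $S^n\to\Fr(Y)$ with a trivialization of the gerbe. Denote its Gysin class by $[b,b']=-[b',b]$. By (G2),
\[
\rk_y[b,b']=\#b^{-1}(y)-\#b'^{-1}(y).
\]

\begin{lemma}\label{swap}
Let $D\subset Y$ be a regular ball with centre $y$. Let $j,j'\colon Y\to Y'$ be morphisms which agree outside a compact subset of $\inte D$. Then $j_*=j'_*$ on $K_1$, and
\[
j'_*x-j_*x=\rk_y(x)\,[j'|_D,j|_D],\qquad x\in K_0(Y).
\]
\end{lemma}

\begin{proof}
Double a slightly smaller ball, outside which $j$ and $j'$ agree, to get $Y^+$. There are two open embeddings $i,i'\colon Y\to Y^+$, and $j,j'$ are their composites with one morphism $Y^+\to Y'$. So it suffices to treat $i,i'$. The kernel of the retraction $K_*(Y^+)\to K_*(Y)$ is a copy of $\Z$ in degree zero, detected by the rank on the new ball. Both $i'_*x-i_*x$ and $[i'|_D,i|_D]$ lie in this kernel. Their ranks there are $\rk_y(x)$ and $1$.
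\end{proof}

\begin{lemma}\label{caps}
Let $Y$ be simply connected and $S$ a finite set of regular points. Let $d\colon\R^n\to Y\setminus S$ be a chart with $y_0=d(0)$ regular. Let $z\in K_0(Y)$ be spherical, with rank zero on $S'=S\cup\{y_0\}$. One can attach finitely many closed $n$-balls, with centres $o_j$, along maps avoiding $S'$, so that the resulting space $Y^\#$ satisfies:
\begin{enumerate}
\item $K_1(Y^\#)=K_1(Y)$ and $K_0(Y^\#)=K_0(Y)\oplus\bigoplus_j\Z q_j$;
\item $\rk_{o_i}(q_j)=\delta_{ij}$ and $\rk_{y_0}(q_j)=-1$;
\item $z$ and each $q_j$ are sums of classes of ball pairs in $Y^\#\setminus S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $z=\gamma_!$. Up to weak equivalence, $Y$ is obtained from the simply connected space $Y\setminus S'$ by attaching one $n$-cell for each point of $S'$. Hence
\[
\pi_n\bigl(\Fr(Y),\Fr(Y\setminus S')\bigr)=\pi_n(Y,Y\setminus S')=\Z^{S'},
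\]
the identification being given by local degrees. These vanish for $\gamma$ by (G2). So we may assume that $\gamma$ avoids $S'$.

Let $W=\{1<|x|<4\}$ and $S^1=\R/\Z$. Start with the map $S^1\times\overline W\to\Fr(Y\setminus S')$ given by the derivative of $d$ at $x$. Change it away from $s=0$ so that its restriction to $S^1\times\{|x|=3\}$ is replaced by the connected sum with $\gamma$. Lemma~\ref{tube} extends it to a submersion
\[
e\colon X=S^1\times W\times\R^n\to Y\setminus S'.
\]
The gerbe is trivial on $X$: for $n=3$ because it is trivial along $\gamma$, and for $n=4$ because it is trivial over $s=0$. Choose a trivialization which agrees over $s=0$ with that of $d$.

The maps $x\mapsto(s,x,0)$, with the given frames, form a loop of fibrewise isomorphisms $TW\to e^*TY$. Its base point is the differential of a map. By Theorem~\ref{GP}, the loop is homotopic relative to the base point to a loop of differentials. Composing with $e$ gives a path of morphisms $h_s\colon W\to Y\setminus S'$ with $h_0=h_1=d|_W$. Close up the cylinder $[0,1]\times\{|x|=3\}$ at both ends by $d$. The resulting sphere has class $z$, for a suitable orientation.

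The map $(t,x)\mapsto(t,h_t(x))$ is a local homeomorphism. So for $s$ uniformly close to $t$, we can write $h_s=h_t\circ\theta$ near $|x|=3$, with $\theta$ close to the inclusion in $C^1$. Cutting off, we obtain $0=s_0<\dots<s_m=1$ and isotopies $\theta_{j,s}$ of $\{|x|<4\}$, for $s_j\leq s\leq s_{j+1}$, which start at the identity, stay close to it, and satisfy
\[
h_s=h_{s_j}\circ\theta_{j,s}\quad\text{near }|x|=3 .
\]
The trivializations on the two sides agree at $s=s_j$, so they can be identified for all these $s$. Put $\theta_j=\theta_{j,s_{j+1}}$.

For $0<j<m$, attach $\{|x|\leq2\}$ along $h_{s_j}$, and let $b_j\colon\{|x|<4\}\to Y^\#$ be the canonical morphism. Put $b_0=b_m=d$. Then $(b_{j+1},b_j\theta_j)$ is a ball pair on $\{|x|\leq3\}$ which avoids $S$. Define
\[
q_j=\sum_{i<j}[b_{i+1},b_i\theta_i].
\]
The $i$-th summand is the class of the part of the cylinder between $s_i$ and $s_{i+1}$, closed up by $b_i$ and $b_{i+1}$. Indeed, $b_i\theta_{i,s}$ deforms that sphere into the ball pair. By (G1) the sum telescopes, and $q_m=\pm z$. This proves (3). Counting preimages gives (2) for $0<j<m$. Then (1) follows from Lemma~\ref{attach}(1).
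\end{proof}

\section{Existence and nonuniqueness of $\Cs$-diagonals}\label{sfin}

Let $A$ and $M$ be as in Theorem~\ref{B}, and let $T$ be the trace simplex of $A$. Fix $\chi\colon K_0(A)\to\Z$, with $\chi=0$ in case (1) and $\chi([1_A])=1$ in case (2). In both cases $K_0(A)=\ker\chi+\Z[1_A]$.

\subsection{Finite stages}

\begin{definition}
Let $\varphi\colon K_*(Y)\to K_*(A)$ be a graded homomorphism. A \emph{weight} assigns an element $w(y)\gg0$ of $\Aff(T)$ to each point of a finite set $S=\supp w$ of regular points, in such a way that
\[
\rho(\varphi(x))=\sum_{y\in S}\rk_y(x)\,w(y),\qquad x\in K_0(Y).
\]
It is \emph{full} if $(\rk_y)_{y\in S}$ identifies $K_0(Y)/\mathrm{torsion}$ with a direct summand of $\Z^S$.
\end{definition}

Points of the support can be moved slightly or split into nearby points. Weights form a convex set, and a nontrivial convex combination with a full weight is full.

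\begin{definition}
A \emph{stage} $(Y,\pi,\varphi,w)$ consists of a simply connected twisted space with dense regular points, a morphism $\pi\colon M\to Y$, a graded homomorphism $\varphi\colon K_*(Y)\to K_*(A)$ and a weight $w$, such that:
\begin{enumerate}[label=(S\arabic*)]
\item $\varphi[\pi]=[1_A]$, and $\varphi$ is bijective on $K_1$ and between the torsion subgroups of $K_0$;
\item every $x\in K_0(Y)$ with $\chi(\varphi(x))=0$ is spherical;
\item a full weight exists.
\end{enumerate}
A \emph{refinement} is a stage $(Y',\pi',\varphi',w')$ with a morphism $j\colon Y\to Y'$ such that $\pi'=j\pi$ and $\varphi'j_*=\varphi$.
\end{definition}

Stages exist. Apply Proposition~\ref{initial} with $\Lambda_1=K_1(A)$ and with $\Lambda_0$ the torsion subgroup of $K_0(A)$. Put the weight $1$ at a regular point where $[\pi]$ has rank one.

For $f\in C(M,\R)$ define
\[
f^\pi(y)=\sum_{\pi(x)=y}f(x),\qquad Lf=\sum_{y\in\supp w}f^\pi(y)\,w(y).
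\]
Since $M$ is compact, $f^\pi$ is bounded, and it is continuous at regular points. The map $L\colon C(M,\R)\to\Aff(T)$ is positive and unital. We say that \emph{close} refinements with some property exist if $L'$ can be made arbitrarily close to $L$ on any finite set of functions. For example, there are close refinements with $Y'=Y$ and $w'$ full.

The next three lemmas concern a given stage. In the first two we put $\varphi'=\varphi j_*^{-1}$, so that (S1) and (S2) are automatic.

\begin{lemma}\label{merge}
Suppose that $w(y)=\sum_ia_{yi}v_i$ for $y\in\supp w$. Here $v_i\gg0$, the $a_{yi}\geq0$ are integers, and each $i$ has some $a_{yi}\neq0$. There are close refinements in which $w'$ is supported on points $p_i$, with $w'(p_i)=v_i$, and $j^{-1}(p_i)$ consists of $a_{yi}$ points as near to $y$ as we wish, for each $y$.
\end{lemma}

\begin{proof}
Split $y$ into $a_{yi}$ nearby points of weight $v_i$, for each $i$. It then suffices to merge two points $y,y'$ of equal weight. Choose a full weight $u$ whose support misses both, and put $S=(\supp w\cup\supp u)\setminus\{y\}$. Apply Lemma~\ref{move} with a small ball $c$ around $y$ and a single small chart $g_1$ around $y'$. Then $y'$ gains exactly one preimage, which lies in $c$, and the other points of $S$ gain none. By \eqref{rank}, deleting $y$ from $w$ gives a weight on $Y'$, and $u$ is still a full weight.
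\end{proof}

\begin{lemma}\label{insert}
Let $y\in\supp w$, and let $g_1,\dots,g_r\colon D^n\to Y\setminus\supp w$ be morphisms. For every sufficiently small ball $c$ around $y$, a finger move inserting the $g_i$ into $c$ gives a refinement with $L'=L$. The weight $w'$ is $w$ with $y$ replaced by $j(y)$.
\end{lemma}

\begin{proof}
Take a full weight $u$ and put $u_\varepsilon=(1-\varepsilon)w+\varepsilon u$ and $S=\supp u_\varepsilon\setminus\{y\}$. Let $c$ miss $S$ and the images of the $g_i$, and apply Lemma~\ref{move}. For $s\in S$ we have $\rk_s\circ j_*=\rk_s+m_s\rk_y$, where $m_s=\#(c\cap j^{-1}(s))$. Since $m_s=0$ on $\supp w$, the function $w'$ is a weight and $L'=L$. To obtain a full weight, assign $u_\varepsilon(s)$ to $s\in S$, and assign $u_\varepsilon(y)-\sum_sm_su_\varepsilon(s)$ to $j(y)$. The last value is strictly positive for small $\varepsilon$.
\end{proof}

\begin{lemma}\label{massless}
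Suppose that $z\in K_0(Y)$ lies in $\ker\varphi$ and has rank zero on $\supp w$. There is a refinement $Y\subset Y^\#$, with the same weight, in which $z$ is a sum of classes of ball pairs avoiding $\supp w$.
\end{lemma}

\begin{proof}
Fix $y_1\in\supp w$. Choose a small chart $d$ near $y_1$ which misses $\supp w$, so that $\rk_{y_0}=\rk_{y_1}$ on $K_0(Y)$. By (S2), Lemma~\ref{caps} applies with $S=\supp w$. Extend $\varphi$ by $\varphi(q_j)=0$. Then (S1) and (S2) hold and $w$ is a weight.

For (S3), take a full weight $u$ on $Y$, moved so that its support is regular in $Y^\#$. Put $t_j=\sum_y\rk_y(q_j)u(y)$. With $\delta_y$ denoting a point mass, consider
\[
(1-\varepsilon)w+\varepsilon u+\kappa(\delta_{y_0}-\delta_{y_1})+\sum_j(\kappa-\varepsilon t_j)\delta_{o_j}.
\]
It pairs with $K_0(Y)$ as $\rho\varphi$ does. It pairs with $q_j$ to $\varepsilon t_j-\kappa+(\kappa-\varepsilon t_j)=0$. Its values are strictly positive if the constant $\kappa>0$ is small and $\varepsilon$ is much smaller. It is full because the $\rk_{o_j}$ vanish on $K_0(Y)$ and are dual to the $q_j$.
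\end{proof}

\begin{proposition}\label{moves}
Every stage has close refinements with any one of the following properties.
\begin{enumerate}
\item A given $g\in\ker\chi$ lies in the image of $\varphi'$.
\item $j_*(\ker\varphi)=0$.
\item Given $f$ with $Lf\gg0$ and a compact set $Q\subseteq Y$, the function $f^{\pi'}$ is nonnegative on $Y'$ and positive on $j(Q)$.
\item Given $a\gg0$ and a nonempty open set $O\subseteq M$, some $h\geq0$ supported in $O$ satisfies $L'h=a$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Choose a full weight $u$. Double a closed half-space inside a regular ball which misses $\supp w\cup\supp u$. This does not change $K$-theory, and all ranks vanish on the new half-space. Double a ball in its interior, and send the class of the resulting ball pair to $g$. Its ranks at the new and old centres are $1$ and $-1$. Extend $w$ and $u$ by the values $t+\rho(g)$ and $t$ at these centres, where $t$ is a large constant. The result is a stage with $L'=L$.

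\smallskip
(2) We may assume that $w$ is full, with support $S$. Put $I=\ker\varphi\subseteq K_0(Y)$. By (S1), $I$ is torsion-free and $K_0(Y)/(I+\mathrm{torsion})$ embeds in $K_0(A)/\mathrm{torsion}$. This quotient is finitely generated, hence free. So there is a homomorphism $\psi\colon K_0(Y)\to I$ which is the identity on $I$. By fullness,
\[
\psi(x)=\sum_{y\in S}\rk_y(x)\,z_y\qquad\text{for some }z_y\in I .
\]

Apply Lemma~\ref{shen} to the $w(y)$, and then Lemma~\ref{merge}. For $z\in I$ we have $\sum_y\rk_y(z)w(y)=0$. Hence the image of $z$ has rank $\sum_y\rk_y(z)a_{yi}=0$ at every $p_i$. By repeated use of Lemma~\ref{massless}, we can now write the image of each $z_y$ as $\sum_l[b_{yl},b'_{yl}]$, with all these balls avoiding the $p_i$.

For each $y\in S$ choose $i(y)$ and a preimage $\tilde y\in Y$ of $p_{i(y)}$ near $y$. Use Lemma~\ref{insert} to insert all $b_{yl}$ with $i(y)=i$ into a ball $c_i$ around $p_i$. Take $c_i$ so small that it misses all the ball pairs and lifts to a regular ball around each such $\tilde y$.

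Let $j_0\colon Y\to Y'$ be the composite of these close refinements. There are now disjoint regular balls $D_{yl}\subset Y$ on which $j_0$ equals $b_{yl}$ and the rank equals $\rk_y$. Define $j$ by replacing $b_{yl}$ with $b'_{yl}$ on $D_{yl}$. By Lemma~\ref{swap}, $j_*=j_{0*}$ on $K_1$, and on $K_0$ we have
\[
j_*x=j_{0*}x-\sum_y\rk_y(x)\,j_{0*}z_y=j_{0*}(x-\psi(x)).
\]
Thus $j_*(I)=0$ and $\varphi'j_*=\varphi$. The ball pairs avoid $\supp w'$, so $j\pi$ and $j_0\pi$ define the same map $L'$. Hence $(Y',j\pi,\varphi',w')$ is the required refinement.

\smallskip
(3) Choose rationals $r_y<f^\pi(y)$ with $\sum_yr_yw(y)\gg0$. Apply Lemma~\ref{shen} to this sum together with the $w(y)$. We obtain $w(y)=\sum_ia_{yi}v_i$ with $\sum_yr_ya_{yi}\geq0$ for each $i$. Discard those $i$ for which all $a_{yi}$ vanish. Then $\sum_yf^\pi(y)a_{yi}>0$. By Lemma~\ref{merge} we may therefore assume that $f^\pi>0$ on $\supp w$, and hence on an open set $O\supseteq\supp w$.

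Cover the compact set $(Q\cup\pi(M))\setminus O$ by finitely many balls which miss $\supp w$. Fix $y\in\supp w$ and $\varepsilon>0$ with $f^\pi\geq\varepsilon$ near $y$. Use Lemma~\ref{insert} to insert each of these balls $m$ times into a small ball $c\subset O$ around $y$, where $m\varepsilon>\sup|f^\pi|$. Now
\[
f^{\pi'}(y')=\sum_{j(s)=y'}f^\pi(s),
\]
and every $s\in c$ contributes at least $\varepsilon$. There is at most one further term, namely $s=y'$ when $y'\in Y\setminus c$. That term is positive if $y'\in O$ and zero if $y'\notin\pi(M)$. If $y'\in(Q\cup\pi(M))\setminus O$, it is outweighed by the inserted balls. This proves (3).

\smallskip
(4) Assume that $w$ is full. Choose $x\in O$ such that $y'=\pi(x)$ is regular and not in $\supp w$. By fullness, $\rk_{y'}=\sum_{y\in\supp w}m_y\rk_y$ for some integers $m_y$. For small $\varepsilon$,
\[
w'=w+\varepsilon a\Bigl(\delta_{y'}-\sum_ym_y\delta_y\Bigr)
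\]
is a weight close to $w$. Take $h\geq0$ supported in $O$, with $h(x)=1/\varepsilon$, which vanishes at the other points of $\pi^{-1}(\supp w')$.
\end{proof}

\subsection{The inductive limit}

\begin{theorem}\label{finite}
Starting from any stage, one can construct a principal Hausdorff \'etale Lie groupoid $G$ with unit space $M$ and a smooth twist $\Sigma$ such that $\Cs_r(G,\Sigma)\cong A$.
\end{theorem}

\begin{proof}
We construct successive refinements $(Y_k,\pi_k,\varphi_k,w_k)$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item The $\varphi_k$ induce an isomorphism $\varinjlim K_*(Y_k)\cong K_*(A)$.
\item Every compact subset of $Y_k$ is mapped into $\pi_l(M)$ for some $l\geq k$.
\item The maps $L_k$ converge pointwise to a map $L$ with dense range. Every nonempty open set supports some $h\geq0$ with $Lh\gg0$.
\item If $Lf\gg0$, then $f^{\pi_k}\geq0$ for all large $k$.
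\end{enumerate}
To do so, fix a dense sequence $(f_i)$ in $C(M,\R)$. At step $k$, apply the four parts of Proposition~\ref{moves} as follows.

Apply (1) to the $k$-th element of $\ker\chi$, and then apply (2). This gives (a). Apply (3) with $f=1$ to the next compact set in a diagonal enumeration of exhaustions of all the $Y_l$. This gives (b). Apply (3) also to each $f_i$ with $i\leq k$ on which the current map $L$ is strictly positive. Finally, apply (4) to the next pair $(O,a)$ from a countable base and a countable dense set of strictly positive functions, each pair occurring infinitely often.

Choose the refinements so close that the maps converge on every $f_i$, and that the function $h$ from step $k$ satisfies $Lh\gg0$ and $\|Lh-a\|<1/k$ in the limit. This gives (c). The inequality $f^\pi\geq0$ passes to refinements, so (d) holds for the $f_i$. It holds in general by approximation from below.

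Let $G=\bigcup_kR(\pi_k)$ with the inductive limit topology. It is a principal \'etale Lie groupoid. It is Hausdorff because it injects continuously into $M\times M$. The twists are compatible and give a smooth twist $\Sigma$. The algebra $\mathcal B=\Cs_r(G,\Sigma)$ is the closure of the increasing union of the $\Cs(\pi_k)$.

\emph{$\mathcal B$ is classifiable.} Let $O\subseteq M$ be open and nonempty, and take $h$ as in (c). Apply (d) to $h-\varepsilon$ for a small constant $\varepsilon>0$. It shows that every nonempty fibre of some $\pi_k$ meets $O$. So $G$ is minimal and $\mathcal B$ is simple.

Each $\Cs(\pi_k)$ is subhomogeneous. Its irreducible representations of any fixed dimension form a space which embeds locally in $\R^n$. By \cite{W} its decomposition rank is at most $n$. So $\mathcal B$ has finite decomposition rank and satisfies the UCT. It is unital and infinite dimensional, hence $\mathcal Z$-stable by \cite{W2}.

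\emph{$K$-theory.} We have $K_*(\Cs(\pi_k))=K_*(\pi_k(M))$. Moreover, $K_*(Y_k)$ is the direct limit over those open subsets which are contained in compact sets. By (b) and (a),
\[
K_*(\mathcal B)=\varinjlim K_*(Y_k)\cong K_*(A),
\]
and the unit is preserved.

\emph{Traces.} Since $G$ is principal, the tracial states of $\mathcal B$ correspond to the $G$-invariant probability measures on $M$. For $\tau\in T$, the measure $\mu_{k,\tau}(f)=(L_kf)(\tau)$ is a combination of counting measures on fibres of $\pi_k$. So it is $R(\pi_k)$-invariant, and $\mu_\tau=\lim_k\mu_{k,\tau}$ is $G$-invariant. The map $\tau\mapsto\mu_\tau$ is continuous and affine, and it is injective by (c).

Suppose that an invariant probability measure $\nu$ is not in its range. By the Hahn--Banach theorem there is $f$ with $Lf\gg0$ and $\nu(f)<0$. But invariance and (d) give, for large $k$,
\[
\nu(f)=\int_M\frac{f^{\pi_k}(\pi_k(x))}{\#\pi_k^{-1}(\pi_k(x))}\,d\nu(x)\geq0 .
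\]
This is a contradiction, so the trace simplex of $\mathcal B$ is $T$.

Finally, let $x\in K_0(\Cs(\pi_k))$ and $l\geq k$. The trace defined by $\mu_{l,\tau}$ takes the value $\rho(\varphi_k(x))(\tau)$ on $x$, because $w_l$ is a weight. Letting $l\to\infty$ shows that the pairings agree. By classification, $\mathcal B\cong A$.
\end{proof}

\subsection{Continuum many conjugacy classes}
Call a point of a twisted space a \emph{branch point} if it cannot be separated from some other point. Regular points are not branch points. Call distinct points $y,y'$ \emph{twins} if there are topological charts $a,a'\colon\R^n\to Y$ with $a(0)=y$ and $a'(0)=y'$ which agree on a dense set. Twins are branch points.

\begin{lemma}\label{twins}
Attaching a set $C$ which is the closure of its interior creates no twins. Each refinement map $j\colon Y\to Y'$ constructed above is injective on the branch points of $Y$. Every pair of twins in $Y'$ is the image of a pair of twins in $Y$.
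\end{lemma}

\begin{proof}
Suppose that $y\in C$ has a twin $y'$. Then $a=a'$ along a sequence in $a^{-1}(\inte C)$ which tends to $0$. As $C$ is closed and Hausdorff, $y'=y$, a contradiction.

So the last two assertions hold for the inclusions we used. They hold for a finger move, which removes a regular ball, attaches a ball, and is the identity outside a regular ball. They are stable under composition, since a map which is injective on branch points sends them to branch points. They are unaffected by changing a morphism on regular balls of its source.
\end{proof}

\begin{theorem}\label{many}
The algebra $A$ contains continuum many pairwise nonconjugate $\Cs$-diagonals of the form given by Theorem~\ref{finite}.
\end{theorem}

\begin{proof}
By Proposition~\ref{initial} and Lemma~\ref{twins}, the first stage constructed above has no twins. Let $\Omega\subseteq\{2,3,\dots\}$. In a regular ball missing $\supp w$, choose disjoint open balls $N_r\cong\R^n$, $r\in\Omega$, centred on one segment. In $N_r$ attach $r-1$ further copies of a closed ray lying on that segment, each by doubling. A closed ray has trivial $K$-theory, so we still have a stage $Y_0$. Its twins are exactly the different copies of one point of a ray. Hence its classes of mutual twins have precisely the cardinalities in $\Omega$.

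Construct $G$ from $Y_0$. We show that the topological groupoid $G$ determines $\Omega$.

First, $R(\pi_k)$ is closed in $R(\pi_l)$ for $l\geq k$. Indeed, let $(x,x')\in R(\pi_l)$ be a limit point. Then $\pi_k(x)$ and $\pi_k(x')$ cannot be separated and have the same image in $Y_l$. They are equal by Lemma~\ref{twins}. So every $R(\pi_k)$ is clopen in $G$, and every connected subset of $G$ lies in one of them.

Call two distinct $G$-orbits \emph{twins} if there is a homeomorphism $\theta$ between open subsets of $M$ with two properties. It sends a point $x$ of the first orbit into the second. On a connected dense open subset of its domain, it is induced by an open bisection of $G$.

Such a bisection is connected, so it lies in some $R(\pi_k)$. Then $\pi_k(x)$ and $\pi_k(\theta(x))$ are twins. By Lemma~\ref{twins} they come from twins in $Y_0$. Conversely, twins in $Y_0$ have charts which agree off a ray. By (b) their images eventually lift to $M$, and by Lemma~\ref{twins} they lie in distinct orbits. The complement of a ray in a ball is connected and dense, so these orbits are twins.

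Different twin points of $Y_0$ give different orbits, again by Lemma~\ref{twins}. Therefore $\Omega$ is the set of cardinalities of the classes of mutually twin orbits. Conjugate diagonals have isomorphic groupoids, so different sets $\Omega$ give nonconjugate diagonals.
\end{proof}

\section{Cartan subalgebras of Kirchberg algebras}\label{skir}

\begin{theorem}\label{infinite}
The conclusion of Theorem~\ref{A} holds for every unital UCT Kirchberg algebra $A$.
\end{theorem}

We obtain the groupoid from a partially defined expanding morphism.

\begin{proposition}\label{expanding}
There are a twisted space $Y$, a morphism $\pi\colon M\to Y$, an open subset $\iota\colon U\to Y$, a morphism $\sigma\colon U\to Y$ and a countable base of open balls in $Y$ with the following properties.
\begin{enumerate}
\item $K_1(U)=0$ and $K_1(Y)\cong K_1(A)$. The map $\iota_*-\sigma_*\colon K_0(U)\to K_0(Y)$ is injective, and its cokernel is isomorphic to $K_0(A)$, with $[\pi]$ corresponding to $[1_A]$.
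\item The points $y$ with $\sigma^i(y)\notin U$ for some $i\geq0$ are dense.
\item For every nonempty open set $O$ and every basic ball $V$, some power $\sigma^k$ with $k\geq1$ maps a ball in $O$ diffeomorphically onto $V$.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Proposition~\ref{initial} with $\Lambda_i=K_i(A)$. Then apply Lemma~\ref{caps} to $z=[\pi]-[1_A]$, with $S=\varnothing$ and $y_0$ a regular point where $[\pi]$ has rank zero. We obtain $Y^0\supset E$ with $K_1(Y^0)=K_1(A)$. The group $K_0(Y^0)$ is the direct sum of $K_0(A)$ and a free group with basis $z,q_1,\dots,q_m$. These basis elements are sums of classes of ball pairs.

We shall attach further cells to obtain $Y^0\subset Y^1\subset\cdots$, with union $Y$, such that
\[
K_0(Y^j)=K_0(Y^{j-1})\oplus\Z d_j,\qquad K_1(Y^j)=K_1(Y^{j-1}),
\]
where $d_j$ is the class of a ball pair. List $z,q_1,\dots,q_m,d_1,d_2,\dots$ as $r_1,r_2,\dots$. Then $r_j$ is available in $Y^{j-1}$.

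Each of these spaces carries a norm $|\cdot|$ on its tangent spaces whose pullback under any morphism from a manifold is locally comparable to a Riemannian metric. Such a norm need not be continuous. It extends over an attached set $C$ by using a metric on $N$, since $g$ is defined near the closure of $N\setminus C$.

\emph{Blocks.} Let $B\subset\R^n$ be the open ball of radius $2$. A \emph{block} $P$ is the part of $E$ lying over $B$, with one closed ball $D\subset B$ away from the handle doubled. As for $E$, the handle kills $\beta$. So $K_1(P)=0$ and $K_0(P)=\Z d$, where $d$ is the class of the pair formed by the second and first copies of $D$. Forgetting the gerbe, $P$ folds onto $B$ and inherits its Euclidean norm.

At step $j$ we produce an open subset $U_j\subset Y^j$ isomorphic to a block and disjoint from $U_1,\dots,U_{j-1}$. We maintain that the complement $F_j$ of $U_1\cup\dots\cup U_j$ in $Y^j$ is the closure of its interior. Each $Y^j$ contributes countably many basic balls, each with a chart extending beyond its closure. We enumerate all pairs $(O,V)$ of basic balls, and treat each pair at a step when it already exists.

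\emph{Step $j$.} Let $(O,V)$ be the current pair. Choose a regular ball $a\colon\overline B\to\inte F_{j-1}$, and choose it inside $O$ if $O$ meets $F_{j-1}$. Write $r_j=\sum_l[b_l,b'_l]$.

Apply Lemma~\ref{fingers} to the inclusion $\overline B\subset E\subset Y^{j-1}$, changing it only away from the handle. We get a morphism which restricts, on disjoint balls, to each $b_l$, to $a$, and to a chart of $V$. Choose $D$ to contain these balls in its interior. Extend to a morphism $s\colon P\to Y^{j-1}$, using the inclusion on the handle and replacing each $b_l$ by $b'_l$ on the second copy of $D$. By compactness there are $\kappa,\lambda>0$ with $|ds(v)|\geq\kappa\|v\|$ and $|da(v)|\leq\lambda\|v\|$, where $\|\cdot\|$ is the Euclidean norm.

Choose $0<t<1$ with $\lambda t\leq\min(1,\kappa/2)$. Attach the handle of $P$ and the second copy of $D$ along $x\mapsto a(tx)$. This embeds $P$ as an open set $U_j$. On the new cells take the norm pulled back by the fold onto $a(tB)$. Let $a'$ be $a$ rerouted through the new copy of $D$, and put $d_j=[a',a]$. Define $\sigma$ on $U_j\cong P$ as $s$, with $a$ replaced by $a'$ on the second copy of $D$. By (G1),
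\begin{equation}\label{rel}
\iota_*d=d_j,\qquad\sigma_*d=d_j-r_j .
\end{equation}
Give $U_j$ the flat norm $\|\cdot\|_U$ equal to $\lambda t$ times the Euclidean norm of $P$. Then
\begin{equation}\label{exp}
|v|\leq\|v\|_U,\qquad|d\sigma(v)|\geq2\|v\|_U ,
\end{equation}
and $U_j$ folds isometrically onto a Euclidean ball of radius at most $2$.

Since $\beta=0$, the new handle adds a copy of $\Z$ to $K$-theory. Take the connected sum of the sphere $\eta$ in $U_j$ with the reverse of the sphere $\eta$ in $E$. The gerbe is trivial along it, and by (G2) its Gysin class generates this copy of $\Z$. As $n\geq4$, Lemma~\ref{handle} kills this class with a further handle, which we put in $F_j$. This completes $Y^j$. We have removed from $F_{j-1}$ an open ball inside a larger regular ball of its interior, and added a handle. So $F_j$ is the closure of its interior.

\emph{Verification.} Put $U=\bigsqcup_jU_j$. Then (1) follows from \eqref{rel}.

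Suppose that (2) fails. Then some closed flat ball $Q\subset U$, of radius $\delta$ say, has all its iterates in $U$. Each $\sigma^k(Q)$ is connected, so it lies in one block. Fold that block. By \eqref{exp} we obtain an immersion of $Q$ into a Euclidean ball of radius $2$ which expands tangent vectors by at least $2^k$. Lifting radial segments shows that its image contains a ball of radius $2^k\delta$. This is impossible for large $k$.

For (3), use (2) to find $i\geq0$ such that $\sigma^i$ maps a ball in $O$ diffeomorphically onto a basic ball $O'\not\subseteq U$. At the step which treated $(O',V)$, we placed in $O'$ a ball which $\sigma$ maps diffeomorphically onto $V$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{infinite}]
Extend $\pi$ to a surjective morphism $p\colon X\to Y$, where $M$ is a component of the manifold $X$. Consider the Deaconu--Renault groupoid
\[
H=\bigcup_{k,l\geq0}H_{k,l},\qquad H_{k,l}=\{(x,k-l,x'):\sigma^kp(x)=\sigma^lp(x')\},
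\]
in which each fibre product $H_{k,l}$ is open. It is a Hausdorff \'etale Lie groupoid. The morphisms $\sigma^kp$ define a smooth twist $\Sigma$ over it. By parts (2) and (3) of Proposition~\ref{expanding}, $H$ is topologically principal and minimal. Hence $\mathcal B=\Cs_r(H,\Sigma)$ is simple.

The closure $\mathcal E$ of the compactly supported sections on $H_{1,0}$ is a correspondence over $\Cs(p)$. Its algebra of compact operators is $\Cs(\sigma p)\subseteq\mathcal B$, which contains the ideal $J$ of $\Cs(p)$ belonging to $U$. Since $U$ is dense, the left action is injective. If an element of $\Cs(p)$ acts as $k\in\Cs(\sigma p)$, the two agree on the dense set of arrows with source over $U$. So they are equal, and the element lies in $J$. Thus $J$ is Katsura's ideal, and $\mathcal E$ induces the map $\sigma_*$ on $K_*(J)=K_*(U)$.

The algebra $\mathcal B$ is generated by $\Cs(p)$ and $\mathcal E$, and the cocycle $k-l$ gives a gauge action. By the gauge-invariant uniqueness theorem \cite{Ka}, $\mathcal B$ is the Cuntz--Pimsner algebra of $\mathcal E$. By the results of the same paper it is nuclear, satisfies the UCT, and fits in a six-term sequence
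\[
K_*(U)\xrightarrow{\ \iota_*-\sigma_*\ }K_*(Y)\longrightarrow K_*(\mathcal B)\longrightarrow K_{*-1}(U).
\]
Hence $(K_0(\mathcal B),[1_M],K_1(\mathcal B))\cong(K_0(A),[1_A],K_1(A))$.

Since $H$ is topologically principal, every nonzero positive element of $\mathcal B$ Cuntz dominates a nonzero positive $h\in C_0(X)$; see \cite{KM}. By Proposition~\ref{expanding}(3), we can cover $M$ by finitely many balls which are carried by bisections into disjoint subsets of $\{h>0\}$. The twist is trivial on these bisections, so a partition of unity gives $1_M\precsim h$. The corner
\[
1_M\mathcal B1_M=\Cs_r(H|_M,\Sigma|_M)
\]
is therefore a unital UCT Kirchberg algebra. It is isomorphic to $A$ by the Kirchberg--Phillips theorem \cite{Ph}.
\end{proof}

\section{An obstruction for the circle}\label{scirc}

\begin{theorem}\label{circle}
Let $A$ be a unital separable simple $\Cs$-algebra with a tracial state $\tau$ such that $\tau(K_0(A))\subseteq\mathbb Q$. If $A$ has a $\Cs$-diagonal with spectrum $\T$, then $K_1(A)\neq0$.
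\end{theorem}

\begin{proof}
Write $A=\Cs_r(G,\Sigma)$ with $G$ principal and minimal. The measure induced by $\tau$ is invariant, has full support and has no atoms. After reparametrization it is Lebesgue measure on $\R/\Z$. Every arrow then lies in a bisection which acts on an arc by $x\mapsto\pm x+a$.

Suppose that $\R/\ell\Z$ is covered by arcs $J_1,\dots,J_k$, with $k\geq4$, of which only cyclically consecutive ones meet. Suppose also that each $J_i$ is embedded isometrically in $\R/\Z$, and that the transition maps are induced by bisections. Choose unitary sections $u_i$ of the twist over these bisections, and a partition of unity $(h_i)$. Consider the self-adjoint matrix with entries $h_i$ at $(i,i)$ and $(h_ih_{i+1})^{1/2}u_i$ at $(i,i+1)$, and with no other entries except their adjoints. It is a projection in $M_k(A)$ of trace $\ell$. Hence $\ell\in\mathbb Q$.

Given an arrow acting by $x\mapsto x+a$, travel along the circle from its range to its source and close up through the arrow. This gives $\ell\equiv\pm a$ modulo $\Z$. Given two arrows acting by $x\mapsto a-x$ and $x\mapsto a'-x$, a closed path through both gives $\ell\equiv\pm(a-a')$. So all the isometries which occur generate a locally finite group.

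Consequently $G$ is an increasing union of open subgroupoids $H$, each generated by the unit space and finitely many bisections over arcs, whose isometries generate a finite group $\Gamma$. Let $V\subset\T$ be a nonempty finite $\Gamma$-invariant set containing the ends of these arcs and the fixed points of the reflections in $\Gamma$.

The ideal of $\Cs_r(H,\Sigma)$ belonging to $\T\setminus V$ is a direct sum of matrix algebras over $C_0(\R)$. There is one summand for each $H$-orbit $e$ of complementary arcs. The quotient is finite dimensional. Since $H$ is principal, its $K_0$-group is generated by the points of $V$. By naturality for $C(\T)\subseteq\Cs_r(H,\Sigma)$, the boundary map sends a point to $\pm[e]\pm[e']$, where $e$ and $e'$ come from the adjacent arcs.

So the sum of coefficients modulo $2$ defines a homomorphism $K_1(\Cs_r(H,\Sigma))\to\Z/2\Z$ which is nonzero on the generator of $K^1(\T)$. This generator survives in every $\Cs_r(H,\Sigma)$. By continuity of $K$-theory it is nonzero in $K_1(A)$.
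\end{proof}

\section*{AI statement}
This paper was written by an AI system and has not been refereed.

\end{document}
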